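# A polynomial time approximation scheme for the number of multi-way contingency tables

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\nu$, we construct a fully polynomial randomized approximation scheme for the number of $\nu$-way contingency tables with prescribed one-dimensional margins, together with an almost uniform sampler. All sides of the table may vary, and the margins are written in binary. The margins in one direction are arbitrary, and the others need only exceed a fixed power of the logarithm of the total sum. No smoothness or balance is assumed. The proof shows that a log-concave integral, defined by an entropy maximization problem, gives the number of tables within a polynomial factor. Its main step rounds a real table to an integer table with an almost optimal loss of entropy.

## 1. Introduction

A $\nu$-way contingency table is a $k_1\times\dots\times k_\nu$ array of non-negative integers with prescribed sums over the coordinate hyperplanes. These sums are called the margins. We ask whether such tables can be counted, within a given relative error, in polynomial time.

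Barvinok and Hartigan [BH10] introduced the maximum entropy Gaussian approximation as an efficient way to estimate such numbers. They proved that it is asymptotically exact for $\nu\ge5$, if the sides are comparable and the entries of the maximum entropy table lie between two positive constants. Benson-Putnins [Be14] reached $\nu\geq 3$ under conditions of a similar kind. These results require smooth margins, and their error for a given table cannot be reduced at will.

For $\nu=2$, exact counting is #P-hard [D+97], while approximate counting and sampling for arbitrary margins were achieved recently [Op26a], [Op26b]; see also [CL26]. Two-way tables form the intersection of two polymatroid base sets, and their constraint matrix is totally unimodular, cf. [LM26]. This structure is lost for $\nu\ge3$. There, polynomial time algorithms are known for special shapes, such as sampling $2\times\dots\times2\times k$ tables [M+03], and when the entries are so large that counting reduces to computing a volume [KV97].

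We give a polynomial time algorithm for every fixed $\nu$ and all shapes. It covers, for example, $n\times n\times n$ tables with average entry $n^{-2}(\ln n)^{O(1)}$, as well as tables whose margins have very different orders of magnitude.

### (1.1) Definitions and notation

We call the $\nu$ indices *directions* and their values *labels*. Label $v$ has a positive integer margin $p_v$, and the margins in each direction sum to $N$. We put
$$n=\max\{2,k_1,\dots,k_\nu\}\quad\text{and}\quad \Theta=\ln N .$$
Constants $C$, and those implied by $O(\cdot)$ and $\lesssim$, depend only on $\nu$. Small cases can be enumerated, so we assume that $N$ is large in terms of $\nu$.

We write $H$ for entropy, $h(q)=-q\ln q-(1-q)\ln(1-q)$, and
$$\varphi(m)=\ln\frac{m!\,e^m}{m^m}\quad\text{for}\quad m=0,1,2,\dots$$
Thus $e^{-\varphi(m)}$ is the probability that a Poisson variable with mean $m$ equals $m$. The function $\varphi$ is increasing, $\varphi(0)=0$, and $\varphi(m)=\frac12\ln(1+m)+O(1)$.

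### (1.2) The approach

Barvinok [Ba08] expressed the number of two-way tables as the integral of a permanent, and compared the permanent with a log-concave function, Gurvits' capacity. For smooth margins this led to a quasi-polynomial algorithm [B+10]. We start from the same representation. For $\nu\ge3$, however, the van der Waerden inequality is not available to bound the integrand from below. We also need upper and lower bounds that agree within a polynomial factor.

The upper bound is an entropy argument in the tradition of [Ra97] and [CK09]. For the lower bound, we round a real table by a martingale, correcting the margins after each random choice. The entropy lost in the corrections is charged to the logarithm of the determinant of a covariance matrix, and the charges telescope. Rounding by constrained martingales is familiar from discrepancy theory [B+18], and following a covariance matrix along a martingale is familiar from stochastic localization [El13]. Completion of a multipartite matching one part at a time, with readjusted distributions, appears in [LL26].

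Finally, we turn the polynomial factor into $1+\epsilon$ by the method of Sinclair and Jerrum [SJ89].

## 2. Main results

### (2.1) Counting and sampling

Our principal result is the following.

**(2.2) Theorem.** *Fix $\nu\ge2$. Suppose that we are given $0<\epsilon<1$ and margins, written in binary, such that*
$$p_v\ \ge\ (\ln N)^{300}\quad\text{for every label } v \text{ in directions } 2,\dots,\nu .$$
*There is a randomized algorithm which, with probability at least $3/4$, computes the number of tables within relative error $\epsilon$. There is also an algorithm which outputs a table whose distribution is within total variation distance $\epsilon$ of the uniform one. Both run in time polynomial in $n$, $\ln N$ and $1/\epsilon$.*

We have not optimized the exponent $300$. We have not been able to remove the lower bound altogether, so the case of very small margins in two or more directions is not covered. The restriction to one-dimensional margins is natural, since for three-way tables with two-dimensional margins even existence is NP-complete [DO04].

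We prove Theorem 2.2 in Section 4.

### (2.3) A log-concave integral

The algorithm passes through partially filled tables, so we need a larger class of counting problems. A *system* consists of the following data.

- For every direction $i$, there is a possibly empty set of at most $n$ labels $v$, with integer margins $p_v\ge0$.
- There is a finite set of *types* $c$. Each has an integer size $G_c\ge0$ and a set $J_c$ of directions, all of which have labels.
- At most one label $s$ is *special*. Its direction contains another label, and a set of types is specified as allowed to use $s$. All other labels are *ordinary* and satisfy $p_v\ge\Theta^{300}$.

If there is no special label, we put $p_s=0$. A *cell* $e$ of type $c=c(e)$ is a choice of one label in each direction of $J_c$, where $s$ may be chosen only if $c$ is allowed to use it. Let $P$ be the polytope of non-negative arrays $\Lambda=(\Lambda_e)$ such that
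$$\sum_{e:\ c(e)=c}\Lambda_e=G_c\quad\text{for all } c\qquad\text{and}\qquad\sum_{e\ni v}\Lambda_e=p_v\quad\text{for all } v .$$
Its integer points are the *tables* of the system, and $Z$ is their number. We always assume that $Z\ge1$, that there are at most $n^\nu$ cells, and that $n\le N$ and $\sum_cG_c\le N$. The problem of Theorem 2.2 is the system whose types are the labels of direction $1$.

In each direction we number the ordinary labels $1,2,\dots$ so that the margins are non-increasing. Let $Y$ be the set of ordinary labels whose number is at least $2$. For $y\in Y$, the notation $w<y$ refers to ordinary labels of the same direction. A *fiber* $f$ in that direction is a cell with its label in that direction erased. We write $fw$ for the cell obtained by inserting $w$, and $\Lambda_{f,<y}=\sum_{w<y}\Lambda_{fw}$.

Let
$$\delta=N^{-3}\quad\text{and}\quad \ell(t)=\ln\frac{1+t}{1+\delta t}\quad\text{for}\quad 0\le t\le\infty .$$
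The function $\ell$ is increasing and concave, with $\ell(0)=0$ and $\ell(\infty)=3\Theta$. Since $\ell(1/t)$ is convex, the homogeneous function $(a,b)\mapsto a\,\ell(a/b)$ is convex. We define
$$R(\Lambda)=\sum_{y\in Y}\frac1{p_y}\sum_f\Lambda_{fy}\,\ell\!\left(\frac{\Lambda_{fy}}{\Lambda_{f,<y}}\right),\qquad O_y(\Lambda)=\sum_{w<y,\ w\le\Theta}\ \sum_f\min\{\Lambda_{fy},\Lambda_{fw}\},$$
and the convex penalty
$$\operatorname{pen}(\Lambda)=\bigl(R(\Lambda)-C_0\ln n\bigr)_++\sum_{y\in Y}\bigl(p_y\Theta^{-28}-O_y(\Lambda)\bigr)_+ ,$$
where $C_0=C_0(\nu)$ is chosen in Lemma 6.3. Finally, let
$$H_0(\Lambda)=\sum_e\Lambda_e\ln\frac{G_{c(e)}}{\Lambda_e},\qquad F(\gamma)=\max_{\Lambda\in P}\Bigl\{H_0(\Lambda)+\sum_e\Lambda_e\ln\gamma_e-N^2\operatorname{pen}(\Lambda)\Bigr\}.$$
The expression in braces is jointly concave in $\Lambda$ and $\gamma$, so $F$ is concave.

**(2.4) Theorem.** *Let $\Pi$ be the cube defined by $N^{-2\nu}\le\gamma_e\le N^2$ for all cells $e$, and let*
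$$\widetilde Z=\Bigl(\prod_c\frac1{G_c!}\Bigr)\Bigl(\prod_{y\in Y}e^{-\varphi(p_y)}\Bigr)\int_\Pi\exp\Bigl\{F(\gamma)-\sum_e\gamma_e\Bigr\}\,d\gamma .$$
*Then*
$$(n+p_s)^{-C}\,\widetilde Z\ \le\ Z\ \le\ n^{C}\,\widetilde Z .$$

For the tables of Theorem 2.2, the factor is $n^{O(1)}$, however large $N$ is. We prove Theorem 2.4 in Section 6.

### (2.5) Rounding with a small loss of entropy

Let us take $G_c$ distinguishable *units* of each type $c$. A *placement* $L$ puts every unit $u$ into a cell $L_u$ of its type. It is *valid* if every label $v$ is used exactly $p_v$ times. A random placement *has mean* $\Lambda\in P$ if each unit of type $c$ goes to cell $e$ with probability $\Lambda_e/G_c$. With independent units, its entropy is $H_0(\Lambda)$.

The next result takes the place of the van der Waerden inequality.

**(2.6) Theorem.** *Let $\Lambda\in P$ satisfy $\operatorname{pen}(\Lambda)\le1$. Then there is a random placement $L$ with mean $\Lambda$ which is valid with probability at least $1-N^{-10}$ and satisfies*
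$$H(L)\ \ge\ H_0(\Lambda)-\sum_{y\in Y}\varphi(p_y)-C\ln(n+p_s).$$

We prove Theorem 2.6 in Section 5.

## 3. Entropy estimates

We begin with random subsets of a given size.

**(3.1) Lemma.** *Let numbers $q_u\in[0,1]$ have integer sum $m$. There are 0-1 random variables $\xi_u$ with $\mathbf E\,\xi_u=q_u$ and $\sum_u\xi_u=m$ such that*
$$H(\xi)\ge\sum_uh(q_u)-\varphi(m)\qquad\text{and}\qquad\mathbf{var}\sum_u\xi_uz_u\le2\sum_uq_u(1-q_u)z_u^2$$
*for all real $z_u$.*

*Proof.* We may assume that $0<q_u<1$. The maximum entropy distribution on $m$-subsets with the given marginals is the law of independent Bernoulli variables conditioned on having sum $m$. Scaling their odds by a common factor, we may assume that their means $q'_u$ sum to $m$.

By Hoeffding's theorem [Ho56], the probability that a sum of independent Bernoulli variables equals its integer mean is at least the corresponding binomial probability. Hence it is at least $e^{-\varphi(m)}$. The relative entropy of $\xi$ with respect to the product law with means $q'_u$ is therefore at most $\varphi(m)$. Replacing $q'_u$ by the true marginals can only decrease it, which gives the first inequality.

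By Newton's inequalities for elementary symmetric polynomials, the variables $\xi_u$ are non-positively correlated. Their sum is constant, so their covariance matrix is a graph Laplacian. It is thus bounded by twice its diagonal. ∎

**(3.2) Lemma.** *Let $\xi_u$ be independent Bernoulli variables with means $q_u$, let $X=\sum_u\xi_u$, and let $p\ge1$ be an integer. Then*
$$\mathbf E\Bigl[\mathbf 1_{X=p}\sum_u\xi_u(1-q_u)\Bigr]\le p\,e^{-\varphi(p)} .$$

*Proof.* By continuity, we may assume that all $q_u<1$. If $\mathbf EX>p$, we decrease all odds by a common factor until $\mathbf EX=p$. This increases $\mathbf{Pr}\{X=p\}$ and every $1-q_u$, and it preserves the conditional law given $X=p$. Hence we may assume that $\mathbf EX\le p$.

The left side equals
$$\sum_uq_u(1-q_u)\,\mathbf{Pr}\{X-\xi_u=p-1\}=\mathbf E\bigl[(X-\mathbf EX)\mathbf 1_{X\ge p}\bigr]\le\mathbf E(X-\mathbf EX)_+ .$$
By convexity, the last quantity does not decrease if we replace each $\xi_u$ by a Poisson variable of the same mean and then add an independent Poisson variable of mean $p-\mathbf EX$. For a Poisson variable of mean $p$, it equals $pe^{-\varphi(p)}$. ∎

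**(3.3) Lemma.** *If a random placement $L$ with mean $\Lambda$ is always valid, then*
$$H(L)\le H_0(\Lambda)-\sum_{y\in Y}\varphi(p_y)+R(\Lambda)+1 .$$

*Proof.* The difference $H_0(\Lambda)-H(L)$ is the relative entropy of $L$ with respect to the independent placement with mean $\Lambda$. We apply the chain rule, one direction at a time. Within a direction, we first reveal which units have the special label, if it is there. We then reveal the ordinary labels, from the last one to label $2$.

Consider the step for $y\in Y$, and write $p=p_y$. Under the independent placement, given the past, the indicators $\xi_u$ of label $y$ are independent. For an undecided unit, the odds are
$$t_u=\frac{q_u}{1-q_u}=\frac{\sum_f\Lambda_{fy}}{\sum_f\Lambda_{f,<y}},$$
where the sums are over the fibers that agree with the type of $u$ and its labels in the earlier directions.

Since $e^{-\ell(t_u)}\le1-q_u+\delta$, the arithmetic-geometric mean inequality and Lemma 3.2 give, under the independent placement,
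$$\mathbf E\Bigl[\mathbf 1_{X=p}\exp\Bigl\{-\frac1p\sum_u\xi_u\ell(t_u)\Bigr\}\Bigr]\le e^{-\varphi(p)}+\delta .$$
By the variational formula for relative entropy, this step contributes at least
$$\varphi(p)-N^{-2}-\frac1p\,\mathbf E\sum_u\xi_u\ell(t_u),$$
where the expectation now refers to $L$. As $L$ has mean $\Lambda$ and $a\,\ell(a/b)$ is subadditive, this expectation is at most $\sum_f\Lambda_{fy}\,\ell(\Lambda_{fy}/\Lambda_{f,<y})$. We sum over $y$. ∎

## 4. Counting and sampling tables

In this section we deduce Theorem 2.2 from Theorem 2.4. Let $M=n^\nu$. The parameters $n$, $N$ and $\Theta$ always refer to the original input.

### (4.1) Computing the integral

The function $V(\gamma)=\sum_e\gamma_e-F(\gamma)$ is convex and $N^{O(1)}$-Lipschitz on $\Pi$. Its values, and its minimum $V_0$, are optima of explicit convex programs over rational polytopes. They can be computed to polynomially many bits by the ellipsoid method [G+88].

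The convex bodies $K_t=\{\gamma\in\Pi:V(\gamma)\le V_0+t\}$, for $t=1,2,\dots$, contain a cube of side $N^{-O(1)}$ and satisfy $\operatorname{vol}K_t\le t^M\operatorname{vol}K_1$. Hence $\int_\Pi e^{-V}$ is within a constant factor of
$$e^{-V_0}\sum_{t\le CM^2}e^{-t}\operatorname{vol}K_t .$$
The volume of a convex body, given by a weak membership oracle and inner and outer balls, can be approximated in randomized polynomial time [D+91]. Thus, in time polynomial in $n$ and $\Theta$, we obtain with high probability a number $\widehat Z$ within a factor $(n+p_s)^{O(1)}$ of $Z$.

### (4.2) A tree of systems

Let
$$d=\bigl\lceil CM^2\bigl(\Theta+\ln(1/\epsilon)\bigr)\bigr\rceil\quad\text{and}\quad T=\bigl\lceil 4\nu dM^2(\Theta^{300}+1)/\epsilon\bigr\rceil,$$
with $C$ large. The root of the tree is the given system. The children of a system are defined by the first rule that applies.

1. Suppose that there is a special label $s$, in direction $i$. If no type is allowed to use it, then $p_s=0$ and we delete $s$. Otherwise, we take an allowed type $c$. There is a child for each integer $0\le k\le\min\{G_c,p_s\}$. In it, $G_c$ and $p_s$ are decreased by $k$, type $c$ is no longer allowed, and there is a new type of size $k$ with directions $J_c\setminus\{i\}$. We discard the child if $p_s$ exceeds the total size of the allowed types.
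2. If a direction has exactly one label, we delete that label and remove the direction from all the sets $J_c$.
3. If a label has margin at most $T$, we declare it special and allow it to all types that have its direction.
4. If any label remains, we take a largest type $c$ with $J_c\ne\emptyset$. There is a child for each cell $e$ of type $c$ and each integer $1\le k\le G_c$. In it, $G_c$ and the margins of the labels of $e$ are decreased by $k$. We discard the child if a margin falls below $\Theta^{300}$.

A system without labels is *terminal* and has $Z=1$. Edges of rule 4 have weight $1/G_c$, and all other edges have weight $1$. Let $a(I)$ be the product of the weights on the path from the root to the node $I$. We cut the tree at depth $d$.

Every node is a system with $p_s\le T$. Indeed, its cells correspond to distinct entries of the original array. Also $Z\ge1$, since the labels in different directions can be assigned independently.

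A uniformly random table $D$ determines a random path from the root. In rules 1–3, the child is determined by $D$. In rule 4, we choose uniformly one of the $G_c$ pairs $(e,k)$ with $k\le D_e$, and subtract $k$ from $D_e$. At every node the remaining table is uniform, and the path visits $I$ with probability
$$a(I)Z(I)/Z(\text{root}).\tag{4.2.1}$$
A terminal node determines the original table.

We claim that the path reaches a terminal node with probability at least $1-\epsilon/2$. Rules 1–3 are used $O(nM)$ times. In rule 4, we have $k>G_c/2M$ with probability at least $1/2$. In that case the total size of the types with $J_c\ne\emptyset$ is multiplied by at most $1-1/(2M^2)$. Hence the path is longer than $d$ with probability at most $\epsilon/4$. Moreover, in rule 4 we have $G_c\ge T/M$, and at most $\nu M(\Theta^{300}+1)$ of the available pairs lead to a discarded child. So the path meets such a child with probability at most $\epsilon/4$.

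### (4.3) Proof of Theorem 2.2

We compute $\widehat Z(I)$ when node $I$ is first examined, and store it. By repetition, we make the probability of an incorrect estimate negligible. We may therefore regard the estimates as fixed numbers within a factor $K=(nT)^{O(1)}$ of the true values, with $\widehat Z=1$ at terminal nodes.

Put $\mu(I)=a(I)\widehat Z(I)$. We run the Metropolis chain for $\mu$ which proposes the parent with probability $1/4$, and a uniformly random child with probability $1/4$. A proposal of a missing node is rejected.

Let $I'$ be a child of $I$, and let $b$ be the number of children of $I$, including discarded ones. The flow through the edge is $\frac14\min\{\mu(I'),\mu(I)/b\}$. We have $Z(I')\le Z(I)$, and $b$ times the weight of the edge is at most $T+1$. Thus the flow is at least
$$\frac{\mu(I')}{4K^2(T+1)} .$$
By (4.2.1), the subtree rooted at $I'$ has mass at most $(d+1)K^2\mu(I')$. The canonical path bound, applied to the paths of the tree, now shows that the relaxation time is $O(d^2K^4T)$.

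The total mass is at most $(d+1)KZ(\text{root})$. Hence both the root and the set of terminal nodes have inverse polynomial stationary probability. Starting from the root, we can therefore estimate
$$\mu(\text{terminal nodes})=\widehat Z(\text{root})\cdot\frac{\mu(\text{terminal nodes})}{\mu(\text{root})}$$
within relative error $\epsilon/2$ in polynomial time. By (4.2.1), this number lies between $(1-\epsilon/2)Z(\text{root})$ and $Z(\text{root})$.

For sampling, we repeat runs of the chain until one ends at a terminal node, and output the corresponding table. By (4.2.1), its distribution is within $\epsilon$ of the uniform one. ∎

## 5. Proof of Theorem 2.6

Let $\sigma=\Theta^{30}$ and $B=\Theta^{70}$. Since $\operatorname{pen}(\Lambda)\le1$, we have $R(\Lambda)\lesssim\ln n$. Also, for each $y\in Y$ we can fix a label $w(y)<y$ with $w(y)\le\Theta$ and
$$\sum_f\min\{\Lambda_{fy},\Lambda_{fw(y)}\}\ge p_y/\sigma .$$
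For a cell $e=fy$ with $\Lambda_e>0$, let
$$t_y(e)=\frac{\Lambda_{fy}}{\Lambda_{f,<y}}\qquad\text{and}\qquad\omega_y(e)=\min\Bigl\{1,\frac{\Lambda_{fw(y)}}{\Lambda_{fy}}\Bigr\}.$$
Both functions vanish on all other cells. Let $\vartheta=\sum_{y\in Y}\ell(t_y)/p_y$.

### (5.1) The rounding process

We process the special label first. We then process the directions in turn, each from its last label to label $2$. The labels of this list that are not yet finished are *pending*, and the first of them is the *current* label $v$.

A state assigns to each unit $u$ a probability distribution $\pi_u$ on the cells of its type. We write $\pi_u(\omega)$ for the mean of a function $\omega$, and $\pi_u(z)$ for the probability of a label $z$. Initially $\pi_u(e)=\Lambda_e/G_{c(e)}$. We maintain
$$\sum_u\pi_u(z)=p_z\quad\text{for all labels } z,\tag{5.1.1}$$
and $\pi_u(z)\in\{0,1\}$ for finished $z$. When no label is pending, the state is a valid placement.

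Some units with $\pi_u(v)=1$ are marked as *committed* to $v$. In a formula concerning a pending label $z$, the symbol $\sum'_u$ denotes the sum over uncommitted units if $z=v$, and over all units otherwise. Let
$$m_z=\sum\nolimits'_u\pi_u(z),\qquad\Gamma_y=\sum\nolimits'_u\pi_u(\omega_y),\qquad\mathcal R=\sum_u\pi_u(\vartheta).$$
Thus $m_z=p_z$ for pending $z\ne v$. Initially $\Gamma_y\ge p_y/\sigma$ and $\mathcal R=R(\Lambda)$.

Put $q_u=\pi_u(v)$ for uncommitted units and $q_u=0$ for committed ones. Let
$$m=m_v\qquad\text{and}\qquad S=\sum_uq_u(1-q_u).$$
A move begins by drawing 0-1 variables $\xi_u$ with constant sum and with means $a_u\le q_u$, in one of three ways.

- If $S\ge B$, we make a *short move*. Here $a_u=q_u/m$ and exactly one $\xi_u$ equals $1$. That unit becomes committed.
- If $S<B$ and $v$ is ordinary, we make a *closing move*. Here $a_u=q_u$, and $\xi$ is given by Lemma 3.1. Label $v$ is then finished.
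- If $S<B$ and $v$ is special, the closing move has $a_u=q_u$ but a different law. We apply Lemma 3.1 to the list of numbers $q_u\le1/2$, obtaining $\xi_u$, and to the list of numbers $1-q_u<1/2$, obtaining $1-\xi_u$. The two sums have the same fractional part, so one dummy entry of the same size makes both sums integers. We couple the two draws so that the dummy variables agree and the draws are conditionally independent given their common value.

In the last case, we have $\sum_u\xi_u=m$. Both rounded sums are at most $m$, so $H(\xi)\ge\sum_uh(q_u)-2\varphi(m)$. In all three cases,
$$\mathbf{var}\sum_u\xi_uz_u\le4\min_{\tau\in\mathbb R}\sum_ua_u(1-a_u)(z_u+\tau)^2 .\tag{5.1.2}$$

Let $\pi_u^1$ be $\pi_u$ conditioned on label $v$, and define $\pi_u^0$ by $\pi_u=a_u\pi_u^1+(1-a_u)\pi_u^0$. The move replaces $\pi_u$ by
$$\pi_u^{+}=(1+\zeta_u)\,\pi_u^{\xi_u},$$
where the functions $\zeta_u$ restore (5.1.1). They depend on $\xi$ and are constructed in Lemma 5.3. That lemma also assigns to the move a *cost* $\lambda\ge0$, determined before $\xi$ is drawn.

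Let $\mathcal E$ be the total cost so far, and let $M_u(e)$ be the product of all the factors $1+\zeta_u(e)$ so far. Consider the conditions
$$|\ln M_u(e)|\le\frac\kappa4,\qquad\Gamma_y\ge\frac{m_y}{2\kappa\sigma},\qquad\mathcal R\le\kappa\Theta^2,\qquad\mathcal E\le\kappa\Theta^4,\tag{5.1.3}$$
for all $u$, all $e$ and all pending $y\in Y$. The state is *good* if they hold with $\kappa=1$, and *admissible* if they hold with $\kappa=2$. The initial state is good. If we reach a state that is not good, the process *fails*, and we place the units independently according to the distributions $\pi_u$. This defines $L$.

Let $y\in Y$ be pending, and let $u$ occur in the sum $\sum'_u$ for $y$. By induction on the moves, for each fiber $f$ there is a number $c_{u,f}\ge0$ such that
$$\pi_u(fy)=c_{u,f}\frac{m_y}{p_y}\Lambda_{fy}M_u(fy),\qquad\pi_u(fw)=c_{u,f}\Lambda_{fw}M_u(fw)\quad\text{for } w<y.\tag{5.1.4}$$
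In an admissible state, any two of the multipliers $M_u(e)$ differ by a factor less than $3$.

Let $x$ be a real vector indexed by the pending labels. We extend it by zero to the other labels, put $x(e)=\sum_{z\in e}x_z$, and define
$$Q(x)=\sum_u\mathbf{var}_{\pi_u}\,x(e).$$
We identify quadratic forms with their matrices.

**(5.2) Lemma.** *In an admissible state, the following hold.*

1. *For pending $y\ne v$, we have $x_y^2\le\Theta^{-260}Q(x)$. If $S\ge B$, then $\|x\|_\infty^2\le3Q(x)/B$.*
2. *We have $\det Q\ge\prod_zS_z$, the product being over pending labels, where $S_s=S$ and*
$$S_y=\sum\nolimits'_u\sum_{e\ni y}\frac{\pi_u(e)}{1+3t_y(e)}\quad\text{for}\quad y\in Y .$$
*Moreover, $S\ge S_v$, and for pending $y\in Y$,*
$$S_y\ge\frac{m_y}{16\sigma}\qquad\text{and}\qquad\ln\frac{m_y}{S_y}\le\frac3{m_y}\sum\nolimits'_u\pi_u\bigl(\ell(t_y)\bigr)+16\sigma\delta .\tag{5.2.1}$$

*Proof.* Let $w=w(y)$. Conditioning on the disjoint pairs of cells $\{fy,fw\}$ and using (5.1.4), we get
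$$Q(x)\ge(x_y-x_w)^2\sum_{u,f}\frac{\pi_u(fy)\pi_u(fw)}{\pi_u(fy)+\pi_u(fw)}\ge\frac{\Gamma_y}4(x_y-x_w)^2\ge\frac{p_y}{16\sigma}(x_y-x_w)^2 .$$
The sequence $y,w(y),w(w(y)),\dots$ avoids $v$ and reaches label $1$ in at most $\Theta$ steps. This gives the first bound.

For each unit, the conditional means of $x(e)$ given $v\in e$ and given $v\notin e$ differ by $x_v+O(\max_{y\ne v}|x_y|)$. Hence
$$|x_v|\le\sqrt{Q(x)/S}+O\bigl(\max_{y\ne v}|x_y|\bigr),$$
which completes Part (1).

For Part (2), we list the pending labels in the order of processing. Then $\det Q$ is the product, over $z$, of the minimum of $Q(x)$ subject to $x_z=1$ and to all later coordinates being $0$. For the current label, this minimum is $S$.

For $z=y\in Y$, such a function $x(e)$ is constant on the cells $fw$ with $w<y$, and is larger by $1$ on $fy$. By (5.1.4), we obtain $Q(x)\ge S_y$.

Since $1/(1+3t_y)\ge\omega_y/4$, we have $S_y\ge\Gamma_y/4$. Finally, $e^{-\ell(t)}\le(1+t)^{-1}+\delta$, so Jensen's inequality gives
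$$\exp\Bigl\{-\frac1{m_y}\sum\nolimits'_u\pi_u\bigl(\ell(3t_y)\bigr)\Bigr\}\le\frac{S_y}{m_y}+\delta\le\frac{S_y}{m_y}(1+16\sigma\delta).$$
It remains to use $\ell(3t)\le3\ell(t)$. ∎

Consider now a move from a good state. We restrict $x$ to the labels that remain pending after the move, so $x_v=0$ for a closing move. Define vectors $\Delta_u$ by $\langle\Delta_u,x\rangle=\pi_u^1(x)-\pi_u^0(x)$, and put
$$Q_0(x)=\sum_u\mathbf E\,\mathbf{var}_{\pi_u^{\xi_u}}\,x(e),\qquad Q_1(x)=\min_{\tau}\sum_ua_u(1-a_u)\bigl(\langle\Delta_u,x\rangle+\tau\bigr)^2 .$$

**(5.3) Lemma.** *One can choose the functions $\zeta_u$ and a number $0\le\lambda\lesssim1$ so that the $\pi_u^+$ are probability distributions satisfying (5.1.1), and the following hold.*

1. *We have $\mathbf E[\zeta_u(e)\mid\xi_u]=0$, $\ |\zeta_u(e)|\lesssim1/B$ and $\mathbf E\,\zeta_u(e)^2\lesssim\lambda/B$.*
2. *The sum $W=\sum_u\pi_u^{\xi_u}(\zeta_u^2)$ satisfies $W\lesssim1$ and $\mathbf EW\le\lambda$.*
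3. *If $Q^+$ is the form of the new state, then $\lambda\lesssim\ln\det(Q_0+Q_1)-\mathbf E\ln\det Q^+$.*

*Proof.* Let $A$ be the set of units for which $\xi_u$ takes its less likely value, taken to be $1$ in case of a tie. We have
$$|A|\le\beta\qquad\text{and}\qquad\|x\|_\infty^2\le\eta\,Q(x),$$
where $(\beta,\eta)=(1,3/B)$ for a short move and $(\beta,\eta)=(\Theta^{101},\Theta^{-260})$ for a closing move. Indeed, in a closing move we have $|A|\le3m\le48\sigma B$ for an ordinary label, by (5.2.1), and $|A|\le2S+2$ for the special label. In all cases, $\beta\eta\le3/B$ and $\beta^2\eta\le1$.

Let $\pi_u^*$ be the distribution corresponding to the more likely value of $\xi_u$. Let $Q_u^*$ be its covariance form, and put $Q^*=\sum_uQ_u^*$. The forms $Q$, $Q_0$ and $Q^*$ differ by $O(\beta\|x\|_\infty^2)$, so they are within a factor of $2$ of each other. Also $Q_u^*\lesssim\eta Q^*$. We write $\|x\|^2=Q^*(x)$.

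Drawing $\xi$ changes the margins by $r=\sum_u(\xi_u-a_u)\Delta_u$. We have $\mathbf Er=0$ and $\|r\|_1\lesssim\beta$. On the finite-dimensional space of random vectors $x=x(\xi)$ with mean zero, consider the linear operator
$$\Phi x=(Q^*)^{-1}\sum_{u\notin A}Q_u^*(x+z_u),\qquad\text{where}\quad z_u=-\mathbf E[x\mid u\notin A]=\frac{\mathbf E[x\mathbf 1_{u\in A}]}{\mathbf{Pr}\{u\notin A\}} .$$
It maps this space to itself. Since $\sum_u\|z_u\|\le2\beta\,\mathbf E\|x\|$, for every outcome we have
$$\|\Phi x-x\|\lesssim\beta\eta\bigl(\|x\|+\mathbf E\|x\|\bigr).$$
Thus $\Phi$ is invertible, and its inverse has norm at most $2$ in both $L^2$ and $L^\infty$. Let $x$ solve $\Phi x=-(Q^*)^{-1}r$, and put $\lambda=\mathbf E\|x\|^2$. Then $\|x\|\lesssim\beta\sqrt\eta$ for every outcome.

We set $\zeta_u=0$ for $u\in A$, and
$$\zeta_u(e)=(x+z_u)(e)-\pi_u^*(x+z_u)\quad\text{for}\quad u\notin A .$$
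The correction changes the pending margins by $Q^*\Phi x=-r$. It does not affect the finished labels, and the margin of each label $1$ is determined by the others. This proves (5.1.1).

Part (1) follows from the choice of $z_u$ and from $\|\cdot\|_\infty\lesssim\sqrt\eta\,\|\cdot\|$. In particular, $1+\zeta_u>0$. Next,
$$W=\sum_{u\notin A}Q_u^*(x+z_u)\lesssim\|x\|^2+\eta\sum_u\|z_u\|^2\lesssim1 .$$
Conditional centering decreases second moments, so $\mathbf EW\le\mathbf E\,Q^*(x)=\lambda$.

Finally, by (5.1.2) and the inequalities $Q_0+Q_1\le Q\le2Q^*$,
$$\lambda\lesssim\operatorname{tr}\bigl((Q_0+Q_1)^{-1}Q_1\bigr)\le\ln\det(Q_0+Q_1)-\ln\det Q_0 .$$
Variance is concave in the distribution, so Part (1) gives $\mathbf EQ^+\le Q_0$. Hence $\mathbf E\ln\det Q^+\le\ln\det Q_0$. ∎

By Part (1), each $\pi_u$ is a martingale. In particular, $L$ has mean $\Lambda$.

### (5.4) The effect of one move

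Let $\omega$ take values in $[0,1]$, and let $X=\sum_u\pi_u(\omega)$. The increment of $X$ is the sum of two terms with mean zero,
$$X_1=\sum_u(\xi_u-a_u)\bigl(\pi_u^1(\omega)-\pi_u^0(\omega)\bigr)\quad\text{and}\quad X_2=\sum_u\pi_u^{\xi_u}(\omega\zeta_u).$$
Using (5.1.2), the bound $\pi_u^*\le2\pi_u$ and the Cauchy–Schwarz inequality, we obtain
$$|X_1|\le2\Theta^{101},\qquad\mathbf EX_1^2\le4\,\mathbf E\sum_u\bigl(\pi_u^+(\omega)^2-\pi_u(\omega)^2\bigr),\qquad X_2^2\le2XW .\tag{5.4.1}$$

In a short move, $m$ decreases by $1$, and for each cell $e\ni v$ the expectation of $\sum'_u\pi_u(e)$ is multiplied by $1-1/m$. Hence, for $y\in Y$,
$$\frac1{m_y}\sum\nolimits'_u\pi_u(e),\quad e\ni y,\quad\text{is a martingale until the closing move of } y.\tag{5.4.2}$$

Suppose that $v\in Y$ and that unit $j$ is chosen in a short move. Before the correction, the new value of $\Gamma_v/m_v$ is
$$\frac1m\sum\nolimits'_{u\ne j}\frac{\pi_u(\omega_v)}{1-a_u},$$
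which is within $3/m$ of the old value. The correction is estimated in the same way as $X_2$. Therefore,
$$\text{the increment of }\Gamma_v/m_v\text{ is }O(1/B),\text{ and its variance is }O(m^{-2}+\lambda/B).\tag{5.4.3}$$

We apply (5.4.1) to $\omega_y$ and to $\Theta^{298}\vartheta\le1$. Together with (5.4.3) and Lemma 5.3, this shows that *a move from a good state always leads to an admissible state*.

Also, $S\ge B/2$ after a short move. Indeed, drawing $\xi$ changes the vector $(q_u)$ by $O(1)$ in the $\ell^1$ norm, and the correction multiplies $S$ by $1+O(1/B)$.

**(5.5) Lemma.** *From any good state of the process, the expected cost of the remaining moves is $O(\Theta^2)$. The expected total cost is*
$$O\bigl(\ln(n+p_s)+\Theta^2\,\mathbf{Pr}\{\text{failure}\}\bigr).$$

*Proof.* If the very first move closes the special label, it costs $O(1)$, and we start the accounting after it. Thus $S\ge B/2$ whenever the special label is current. Let
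$$\Xi=\ln\det Q-\sum_{z\text{ pending}}\ln m_z .$$
By Hadamard's inequality, $\Xi\le0$. By Lemma 5.2, we have $-\Xi\lesssim\mathcal R+\Theta\lesssim\Theta^2$ in every admissible state. When no label is pending, $\Xi=0$.

For a given move, consider the form
$$\widehat Q(x,\tau)=Q_0(x)+\sum_ua_u(1-a_u)\bigl(\langle\Delta_u,x\rangle+\tau\bigr)^2 .$$
It is the sum of the variances of $x(e)+\tau\xi_u$, where $e$ has law $\pi_u^{\xi_u}$ given $\xi_u$. Taking the Schur complement gives
$$\det\widehat Q=\det(Q_0+Q_1)\sum_ua_u(1-a_u).$$

In a closing move, $\widehat Q$ is $Q$, with $\tau$ in the role of $x_v$. In a short move, given $e\ni v$, the variable $\xi_u$ of an uncommitted unit is Bernoulli with mean $1/m$. Hence
$$\widehat Q(x,\tau)=Q\Bigl(x+\frac\tau m\mathbf 1_v\Bigr)+\Bigl(1-\frac1m\Bigr)\tau^2\qquad\text{and}\qquad\det\widehat Q=\frac{m-1}m\det Q .$$
In both cases, Part (3) of Lemma 5.3 yields
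$$\lambda\lesssim\Xi-\mathbf E\,\Xi^++\chi,\qquad\text{where}\quad\chi=\begin{cases}-\ln\bigl(1-\sum_ua_u^2\bigr)&\text{for a short move,}\\ \ln(m/S)&\text{for a closing move.}\end{cases}\tag{5.5.1}$$

It remains to sum the terms $\chi$. In a short move, $\chi\le2\sum_ua_u^2\le2/m$. Thus the moves of the special label contribute $O(\ln(2+p_s))$. By (5.2.1), the moves of any one ordinary label contribute $O(\Theta)$.

Now let $y\in Y$ be a label whose processing has not begun. In its short move with $m_y=m$, the Cauchy–Schwarz inequality and (5.1.4) give
$$\sum_uq_u^2\le\sum\nolimits'_u\sum_f\frac{\pi_u(fy)^2}{\sum_{w\le y}\pi_u(fw)}\le\sum\nolimits'_u\sum_{e\ni y}\pi_u(e)\min\Bigl\{1,\frac{3t_y(e)m}{p_y}\Bigr\}.$$
For $p\le N$, we have
$$\sum_{m=1}^p\frac1m\min\Bigl\{1,\frac{3tm}p\Bigr\}\lesssim\min\{\ln(1+t),\Theta\}\lesssim\ell(t).$$
We combine these bounds with (5.4.2), and use (5.2.1) for the closing move. By optional stopping, the expected contribution of $y$ is at most
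$$\frac C{p_y}\sum_u\pi_u\bigl(\ell(t_y)\bigr)+16\sigma\delta,$$
where the $\pi_u$ are the present distributions. Summing over such $y$ gives $O(\mathcal R+1)$.

Both assertions follow by summing (5.5.1), since initially $\mathcal R\lesssim\ln n$. ∎

**(5.6) Lemma.** *The process fails with probability at most $N^{-10}$.*

*Proof.* Call an event *likely* if its complement has probability $O(N^{-\nu-12})$. We use two facts.

First, suppose that non-negative predictable terms are each at most $K$, and that the conditional expectation of the remaining sum is always at most $K$. Repeated use of Markov's inequality shows that the total exceeds $3jK$ with probability at most $2^{-j}$. So the total is likely to be $O(K\Theta)$.

Second, consider a martingale whose increments are at most $b$ in absolute value. By Freedman's inequality [Fr75], the probability that it ever deviates by $t$, while the sum of its conditional variances is at most $V$, is at most
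$$2\exp\Bigl\{-\frac{t^2}{2(V+bt)}\Bigr\}.$$

By the first fact and Lemma 5.5, it is likely that $\mathcal E\lesssim\Theta^3$.

Fix $u$ and $e$. We apply Freedman's inequality to the sum of the terms $\zeta_u(e)$ and to the centered sum of their squares. By Lemma 5.3, it is likely that $|\ln M_u(e)|\lesssim\Theta^3/\sqrt B$ at all times.

Next, suppose that the quantity $X$ of Section 5.4 stays below a number $\mu\ge\Theta^{300}$. Then $\sum_u\pi_u(\omega)^2\le\mu$. By (5.4.1) and the first fact, the sum of the conditional variances of the terms $X_1$ is likely to be $O(\mu\Theta)$. For the terms $X_2$, this sum is at most $2\mu\mathcal E$. Hence it is likely that $X$ stays within $O(\sqrt\mu\,\Theta^3)$ of its initial value.

We apply this to $\Theta^{298}\mathcal R$ with $\mu=2\Theta^{300}$. We also apply it to $\Gamma_y$ with $\mu=p_y$, until $y$ becomes current. From then on, by (5.4.3), it is likely that $\Gamma_y/m_y$ changes by
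$$O\bigl(\sqrt{\Theta^5/B}\bigr)=o(1/\sigma).$$

We have listed $O(N^{\nu+1})$ likely events. If they all occur, then (5.1.3) holds with $\kappa=1$ throughout. ∎

### (5.7) Proof of Theorem 2.6

It remains to bound the entropy. For a state, let
$$\Psi=\sum_uH(\pi_u)-H(L\mid\text{state}).$$
Initially $\Psi=H_0(\Lambda)-H(L)$. When the process ends, with or without failure, $\Psi=0$.

For one move,
$$H(L\mid\text{state})=H(\xi)+\mathbf E\,H(L\mid\text{new state})-H(\xi\mid L,\text{state}).$$
By Part (1) of Lemma 5.3, the expected entropy lost in passing from $\pi_u^{\xi_u}$ to $\pi_u^+$ equals the expected relative entropy of $\pi_u^+$ with respect to $\pi_u^{\xi_u}$. Summed over $u$, this is at most $\mathbf EW\le\lambda$. Consequently,
$$\Psi-\mathbf E\Psi^+\le\lambda+\sum_u\bigl(H(\pi_u)-\mathbf EH(\pi_u^{\xi_u})\bigr)-H(\xi)+H(\xi\mid L,\text{state}).\tag{5.7.1}$$

In a closing move, the sum equals $\sum_uh(q_u)$ and the last term vanishes. The right side of (5.7.1) is then at most $\lambda+\varphi(m)$ for an ordinary label, and at most $\lambda+2\varphi(m)$ for the special one.

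In a short move, the sum equals $\sum_uh(a_u)-m\,h(1/m)$. Also,
$$\sum_uh(a_u)-H(\xi)=-\sum_u(1-a_u)\ln(1-a_u)\le1 .$$
The chosen unit is one of the previously uncommitted units that have label $v$ in $L$. Their expected number is $m$, so the last term in (5.7.1) is at most $\ln m$. Thus the right side is at most
$$\lambda+1-m\,h(1/m)+\ln m=\lambda+\varphi(m)-\varphi(m-1).$$

Summing over the moves, we get
$$H_0(\Lambda)-H(L)\le\sum_{y\in Y}\varphi(p_y)+2\varphi(p_s)+\mathbf E\,\mathcal E .$$
Lemmas 5.5 and 5.6 complete the proof. ∎

## 6. Proof of Theorem 2.4

Let
$$\operatorname{per}(\gamma)=\sum_{L\text{ valid}}\ \prod_u\gamma_{L_u}=\Bigl(\prod_cG_c!\Bigr)\sum_{\text{tables }D}\ \prod_e\frac{\gamma_e^{D_e}}{D_e!}.$$
Integrating term by term, as in [Ba08], we obtain
$$Z=\Bigl(\prod_c\frac1{G_c!}\Bigr)\int_{\gamma>0}\operatorname{per}(\gamma)\exp\Bigl\{-\sum_e\gamma_e\Bigr\}\,d\gamma .\tag{6.0.1}$$

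Let $D$ be a uniformly random table. Given $D$, let the $\gamma_e$ be independent gamma variables with shapes $1+D_e$ and scale $1$. The density of $\gamma$ is then proportional to the integrand in (6.0.1). We will show that the array
$$\Lambda^*=\mathbf E[D\mid\gamma]$$
usually has zero penalty.

Fix $y\in Y$ and write $p=p_y$. Given $D$, choose a fiber $f$ with probability $D_{fy}/p$, independently of $\gamma$. We denote probabilities and expectations involving this fiber by $\mathbf{Pr}_y$ and $\mathbf E_y$.

**(6.1) Lemma.** *Let $A$ be a set of $j$ labels $w<y$, and let $t_w\ge j+1$. Then*
$$\mathbf{Pr}_y\Bigl\{1+D_{fw}\le\frac{1+D_{fy}}{t_w}\ \text{ for all } w\in A\Bigr\}\le(j+1)\prod_{w\in A}\frac{j+1}{t_w}.$$

*Proof.* Fix $f$ and $w\in A$. Condition on the entries of all cells containing neither $y$ nor $w$, and on the sums $r_g=D_{gy}+D_{gw}$ for all fibers $g$. The probability of a given value of $D_{fy}$ is proportional to the coefficient of $z^{p-D_{fy}}$ in
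$$\prod_{g\ne f}(1+z+\dots+z^{r_g}).$$
This polynomial is symmetric and unimodal, of degree $p+p_w-r_f$, and $p_w\ge p$. Hence, if $D_{fy}>D_{fw}$, moving one unit from $fy$ to $fw$ does not decrease the probability.

Now condition only on $b=D_{fy}+\sum_{w\in A}D_{fw}$. The probability mass function of $(D_{fw})_{w\in A}$ is non-decreasing in each coordinate on the cube $0\le D_{fw}\le b/(j+1)$.

The event of the lemma lies in the corner $1+D_{fw}\le(1+b)/t_w$ of this cube. The corner contains at most a fraction $\prod_w(j+1)/t_w$ of its integer points, and therefore at most that fraction of its probability. On the cube, we have $b/(j+1)\le D_{fy}\le b$. Weighting by $D_{fy}/p$ and summing over $b$ and $f$ completes the proof. ∎

For $w<y$, let
$$U_w=\sum_{g:\ D_{gw}>0}(1+D_{gy}).$$
We call $w$ *poor* if $U_w<p/16$, and *rich* otherwise.

**(6.2) Lemma.** *Let $A$ be a set of $j$ labels $w<y$, where $1\le j\le\Theta$. The probability that all of them are poor is at most $\Theta^{-90j}+N^{-100}$.*

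*Proof.* Let $t=p^{2/3}\ge\Theta^{200}$.

Suppose first that all $w\in A$ are poor and that the entries $D_{fy}\ge t$ have sum at least $p/2$. For each $w\in A$, the fibers with $D_{fw}>0$ carry at most $1/8$ of this sum. Hence the random fiber $f$ has probability at least $1/4$ of satisfying both $D_{fy}\ge t$ and $D_{fw}=0$ for at least half of the labels $w\in A$. By Lemma 6.1, this case has probability at most
$$4\cdot2^j(j'+1)\Bigl(\frac{j'+1}t\Bigr)^{j'}\le\Theta^{-90j},\qquad\text{where}\quad j'=\lceil j/2\rceil .$$

For the remaining case, fix one label $w\in A$ and condition on the other entries and the sums $r_g$, as in Lemma 6.1. For fibers with $r_g<t$, put
$$T_g=(1+D_{gy})\mathbf 1_{D_{gw}>0}\qquad\text{and}\qquad X_g=D_{gy}\mathbf 1_{D_{gw}=0}-2T_g .$$
If $w$ is poor and the entries $D_{gy}<t$ have sum at least $p/2$, then $\sum_gX_g\ge p/4$.

The entries $D_{gw}$ are distributed as independent variables with $\mathbf{Pr}\{D_{gw}=k\}$ proportional to $\tau^k$ for $0\le k\le r_g$, conditioned on having sum $p_w$. Here $\tau>0$ is arbitrary. The sum has a log-concave distribution, and $p_w\ge\frac12\sum_gr_g$. So we can choose $\tau\ge1$ for which $p_w$ is a mode. The conditioning event then has probability at least $1/(N+1)$.

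For the independent variables,
$$r_g\mathbf{Pr}\{D_{gw}=0\}\le\mathbf{Pr}\{D_{gw}>0\}\le\mathbf ET_g .$$
Hence $\mathbf EX_g\le-\mathbf ET_g$, $\ \mathbf EX_g^2\le5t\,\mathbf ET_g$ and $|X_g|\le2t$. It follows that $\mathbf E\exp\{X_g/(10t)\}\le1$. The probability of this case is therefore at most
$$(N+1)\exp\{-p^{1/3}/40\}\le N^{-100}.\qquad∎$$

**(6.3) Lemma.** *For a suitable $C_0=C_0(\nu)$, we have $\operatorname{pen}(\Lambda^*)=0$ with probability at least $3/4$.*

*Proof.* For $w<y$, define
$$K_w=\sum_gD_{gw}\frac{\gamma_{gy}}{\gamma_{gw}}\qquad\text{and}\qquad\rho_w=\rho_w(f)=\frac{\gamma_{fw}}{\gamma_{fy}}\cdot\frac{K_w}p .$$
Given $\gamma$, the table $D$ is that of a valid placement chosen with probability proportional to $\prod_u\gamma_{L_u}$. Exchanging the labels $y$ and $w$ between a unit in $fy$ and a unit in $gw$ is a bijection. It gives
$$\mathbf E[D_{fy}D_{gw}\mid\gamma]\,\frac{\gamma_{fw}\gamma_{gy}}{\gamma_{fy}\gamma_{gw}}=\mathbf E[D_{fw}D_{gy}\mid\gamma].$$
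Summing over $g$, we obtain
$$\Lambda^*_{fw}=\mathbf E\bigl[D_{fy}\,\rho_w(f)\mid\gamma\bigr].\tag{6.3.1}$$
We will also use the sum $\Sigma_w=\sum_{g:\,D_{gw}>0}\gamma_{gy}$. Given $D$, it is a gamma variable with shape $U_w$.

*The bound for $R$.* By (6.3.1) and Jensen's inequality, the expected contribution of $y$ to $R(\Lambda^*)$ is at most
$$\mathbf E_y\,\ell\Bigl(1\Big/\sum_{w<y}\rho_w\Bigr).\tag{6.3.2}$$
We show that this is $O(1/y)$. By convexity,
$$K_w^{-2}\le\Sigma_w^{-2}\sum_{g:\ D_{gw}>0}\frac{\gamma_{gy}}{\Sigma_w}\Bigl(\frac{\gamma_{gw}}{D_{gw}}\Bigr)^2 .$$
Hence $\mathbf E[(p/K_w)^2\mid D]\lesssim1$ if $w$ is rich.

Let $A$ be a set of at most four labels $w<y$. If they are all rich, the Cauchy–Schwarz and Hölder inequalities give
$$\mathbf E_y\Bigl[\prod_{w\in A}\rho_w^{-1/4}\Bigm| D,f\Bigr]\lesssim\prod_{w\in A}\Bigl(\frac{1+D_{fy}}{1+D_{fw}}\Bigr)^{1/4}.$$
By Lemma 6.1, applied to the subsets of $A$, the right side has bounded expectation. Thus
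$$\mathbf E_y\Bigl[\mathbf 1_{\text{all } w\in A\text{ are rich}}\prod_{w\in A}\rho_w^{-1/4}\Bigr]\lesssim1.\tag{6.3.3}$$

Consider the event that at least half of the labels $w<y$ are poor. If $y-1\le4\Theta$, its probability is $O(\Theta^{-90})$, by Lemma 6.2 with $j=1$. Otherwise, counting the subsets of $j=\lfloor\Theta\rfloor$ poor labels bounds its probability by
$$4^j\bigl(\Theta^{-90j}+N^{-100}\bigr)\le N^{-50}.$$
As $\ell\le3\Theta$, this event contributes $O(1/y)$ to (6.3.2).

Outside this event, if $y\le9$, we use $\ell(t)\lesssim t^{1/4}$ and (6.3.3) with $|A|=1$. If $y\ge10$, the arithmetic-geometric mean inequality gives
$$\Bigl(\sum_{w<y}\rho_w\Bigr)^{-1}\lesssim\frac1{y^5}\sum_A\prod_{w\in A}\rho_w^{-1/4},$$
where $A$ runs over the sets of four rich labels. We then use $\ell(t)\le t$ and (6.3.3).

Summing over $y$, we get $\mathbf E\,R(\Lambda^*)\lesssim\ln n$. We choose $C_0$ so that $R(\Lambda^*)\le C_0\ln n$ with probability at least $9/10$.

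*The bound for $O_y$.* Let $j=\min\{y-1,\lfloor\Theta\rfloor\}$. Except with probability $N^{-100}$, we have $\gamma_e\le\Theta^2(1+D_e)$ for all cells $e$, and $\Sigma_w\ge U_w/2$ for all rich $w$. In that case $K_w\ge p/(64\Theta^2)$ for rich $w$. Hence $\rho_w<\Theta^{-27}$ implies one of three alternatives:
$$w\text{ is poor},\qquad1+D_{fw}\le\Theta^{-12}(1+D_{fy}),\qquad\gamma_{fw}\le64\,\Theta^{-11}(1+D_{fw}).$$

The probability that a given alternative holds for $j'\le j$ given labels is at most $\Theta^{-10j'}+N^{-100}$. For the first alternative this is Lemma 6.2, and for the second it is Lemma 6.1. For the third it follows from the conditional independence of the gamma variables.

If $\rho_w<\Theta^{-27}$ for all $w\le j$, then one alternative holds for at least $j/3$ labels. Therefore,
$$\mathbf{Pr}_y\Bigl\{\max_{w\le j}\rho_w<\Theta^{-27}\Bigr\}\le\Theta^{-3j}+N^{-50}.$$
The sum of these bounds over $y\in Y$ is $o(1)$. So, with probability $1-o(1)$, each of these events has conditional probability at most $1/2$ given $\gamma$. In that case, by (6.3.1) and the concavity of the minimum,
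$$O_y(\Lambda^*)\ge p_y\,\mathbf E_y\Bigl[\sum_{w\le j}\min\{1,\rho_w\}\Bigm|\gamma\Bigr]\ge\tfrac12p_y\Theta^{-27}\ge p_y\Theta^{-28}$$
for all $y\in Y$. ∎

### (6.4) Proof of Theorem 2.4

We begin with the upper bound. With probability at least $1/2$, we have both $\gamma\in\Pi$ and $\operatorname{pen}(\Lambda^*)=0$. For such $\gamma$, choose a valid placement $L$ with probability proportional to $\prod_u\gamma_{L_u}$. It has mean $\Lambda^*$, so Lemma 3.3 gives
$$\ln\operatorname{per}(\gamma)=H(L)+\sum_e\Lambda_e^*\ln\gamma_e\le F(\gamma)-\sum_{y\in Y}\varphi(p_y)+C_0\ln n+1 .$$
These $\gamma$ account for at least half of the integral (6.0.1). Hence $Z\le n^C\widetilde Z$.

For the lower bound, fix any $\gamma\in\Pi$, and let $\Lambda$ attain the maximum that defines $F(\gamma)$. The function $H_0(\Lambda)+\sum_e\Lambda_e\ln\gamma_e$ is $O(N\Theta)$ on $P$, and by Lemma 6.3 some point of $P$ has zero penalty. Hence $\operatorname{pen}(\Lambda)\le1$.

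Let $L$ be the placement of Theorem 2.6, and let $L'$ be $L$ conditioned on being valid. The discarded event has probability at most $N^{-10}$. Therefore the conditioning decreases the entropy by $O(1)$ at most, and changes $\mathbf E\sum_u\ln\gamma_{L_u}$ by $O(1)$. By the Gibbs variational inequality,
$$\ln\operatorname{per}(\gamma)\ge H(L')+\mathbf E\sum_u\ln\gamma_{L'_u}\ge F(\gamma)-\sum_{y\in Y}\varphi(p_y)-C\ln(n+p_s).$$
Integrating over $\Pi$ and using (6.0.1), we obtain $Z\ge(n+p_s)^{-C}\widetilde Z$. ∎

## References

[B+18] N. Bansal, D. Dadush, S. Garg and S. Lovett, *The Gram–Schmidt walk: a cure for the Banaszczyk blues*, Proc. 50th ACM Symposium on Theory of Computing, 2018.

[Ba08] A. Barvinok, *Enumerating contingency tables via random permanents*, Combin. Probab. Comput. **17** (2008), 1–19.

[BH10] A. Barvinok and J.A. Hartigan, *Maximum entropy Gaussian approximations for the number of integer points and volumes of polytopes*, Adv. in Appl. Math. **45** (2010), 252–289.

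[B+10] A. Barvinok, Z. Luria, A. Samorodnitsky and A. Yong, *An approximation algorithm for counting contingency tables*, Random Structures Algorithms **37** (2010), 25–66.

[Be14] D. Benson-Putnins, *Counting integer points in multi-index transportation polytopes*, preprint arXiv:1402.4715 (2014).

[CL26] X. Chen and K. Liu, *An FPRAS for counting common bases of two matroids*, preprint arXiv:2610.06724 (2026).

[CK09] B. Cuckler and J. Kahn, *Entropy bounds for perfect matchings and Hamiltonian cycles*, Combinatorica **29** (2009), 327–335.

[DO04] J.A. De Loera and S. Onn, *The complexity of three-way statistical tables*, SIAM J. Comput. **33** (2004), 819–836.

[D+91] M. Dyer, A. Frieze and R. Kannan, *A random polynomial-time algorithm for approximating the volume of convex bodies*, J. ACM **38** (1991), 1–17.

[D+97] M. Dyer, R. Kannan and J. Mount, *Sampling contingency tables*, Random Structures Algorithms **10** (1997), 487–506.

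[El13] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. **23** (2013), 532–569.

[Fr75] D.A. Freedman, *On tail probabilities for martingales*, Ann. Probab. **3** (1975), 100–118.

[G+88] M. Grötschel, L. Lovász and A. Schrijver, *Geometric Algorithms and Combinatorial Optimization*, Springer, Berlin, 1988.

[Ho56] W. Hoeffding, *On the distribution of the number of successes in independent trials*, Ann. Math. Statist. **27** (1956), 713–721.

[KV97] R. Kannan and S. Vempala, *Sampling lattice points*, Proc. 29th ACM Symposium on Theory of Computing, 1997.

[LM26] J. Leake and M. Mohammadi Yekta, *Log-concavity and approximate counting for totally unimodular polytopes*, preprint arXiv:2609.39917 (2026).

[LL26] H. Li and X. Liu, *Unbounded GHZ dimension from fixed-order multiphoton sources*, preprint arXiv:2611.32673 (2026).

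[M+03] T. Matsui, Y. Matsui and Y. Ono, *Random generation of $2\times\dots\times2\times J$ contingency tables*, Technical Report METR 2003-03, University of Tokyo, 2003.

[Op26a] OpenAI, *Exact uniform sampling of contingency tables with arbitrary margins*, preprint, github.com/openai/math (2026).

[Op26b] OpenAI, *An FPRAS for cell-bounded contingency tables*, preprint, github.com/openai/math (2026).

[Ra97] J. Radhakrishnan, *An entropy proof of Bregman's theorem*, J. Combin. Theory Ser. A **77** (1997), 161–164.

[SJ89] A. Sinclair and M. Jerrum, *Approximate counting, uniform generation and rapidly mixing Markov chains*, Inform. and Comput. **82** (1989), 93–133.
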